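# 1-out-of-(n+1) Maximin Share Allocations Need Not Exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** A question going back to Budish (2011) asks whether $n$ agents with additive valuations can always be given their 1-out-of-$(n+1)$ maximin shares. We show that they cannot, and that no constant number of extra bundles suffices. For every sufficiently large $n$, there is an instance with only two distinct valuations that has no 1-out-of-$(n+c)$ maximin share allocation, where $c=\Omega(\log^* n)$. The analogous result holds for chores. The same lower bound applies to the number of goods that must be duplicated, chores that must be discarded, or agents that must be left out to achieve exact maximin fairness.

## 1. Introduction

Let $M$ be a finite set of indivisible items and let $v$ be a nonnegative additive function on $M$. If the items are goods, the *1-out-of-$d$ maximin share* of $v$ is
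$$\mu^d(v)=\max_{(S_1,\dots,S_d)}\ \min_j v(S_j),$$
where the maximum is over partitions of $M$ into $d$ possibly empty bundles. If the items are chores and $v$ measures cost, the share is
$$\bar\mu^d(v)=\min_{(S_1,\dots,S_d)}\ \max_j v(S_j).$$
An allocation to $n$ agents is *1-out-of-$d$ MMS* if every agent $i$ receives value at least $\mu^d(v_i)$, or, for chores, cost at most $\bar\mu^d(v_i)$. The case $d=n$ is the ordinary maximin share (MMS).

Budish [5] obtained the 1-out-of-$(n+1)$ guarantee by allowing some goods to be over-allocated. Whether it can be obtained for additive valuations without over-allocation has been asked repeatedly [1, 2, 12, 13, 15]. Ezra and Garbuz [7] record the question as open in September 2026.

### Best previous results

For goods, the following values of $d$ always suffice.

| $d$ | Source |
|---|---|
| $2n-2$ | Aigner-Horev and Segal-Halevi [1] |
| $\lceil 3n/2\rceil$, then $\lfloor 3n/2\rfloor$ | Hosseini and Searns [12]; Hosseini, Searns and Segal-Halevi [13] |
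| $4\lceil n/3\rceil$ | Akrami, Garg, Sharma and Taki [2] |
| $n+O(\sqrt{n\log n})$ | Ezra and Garbuz [7] |
| $n+O(\log^2 n)$ | Feige and Grinberg [8] |

Schwerdtfeger [18] proved that $d=n+1$ suffices for $n=4$. For chores, known guarantees include $d=\lfloor 3n/4\rfloor$ [14] and $d=\lfloor 9n/11\rfloor$ [10].

On the negative side, Kurokawa, Procaccia and Wang [15] showed that $d=n$ does not suffice. Later work increased the multiplicative loss at $d=n$ [9, 20], most recently to $\Omega(1/\log n)$ [21]. To our knowledge, no additive counterexample was known for any $d>n$.

Another relaxation keeps $d=n$ but duplicates goods or discards chores [3, 4, 22]. Akrami et al. [3] note that, as far as was known, a single copy of a single good might always suffice.

### New results

Let $\operatorname{tow}(0)=1$ and $\operatorname{tow}(t+1)=2^{\operatorname{tow}(t)}$. Let $\log^* n$ be the least $t$ with $\operatorname{tow}(t)\ge n$.

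**Theorem 1.** *Let $c\ge1$ and $n\ge\operatorname{tow}(25000c)$ be integers.*

*(a) There is an instance with $n$ agents and $3(n+c)$ goods in which every allocation leaves more than $c$ agents below their 1-out-of-$(n+c)$ maximin shares.*

*(b) There is an instance with $n$ agents and $3(n-c)$ chores in which every allocation of all but at most $c$ chores gives some agent a cost above her 1-out-of-$(n-c)$ maximin share of the full set of chores.*

*Each instance has only two distinct additive valuations, and its item values are positive integers of magnitude $O(n^2)$.*

Taking $c=1$ answers Budish's question negatively.

### Dubious chores

Hosseini, Kavner, Wąs and Xia [11] introduced *dubious chores*, which cost their holder nothing but look costly to everyone else. They attach such chores to bundles so that other agents stop wanting those bundles, and they measure unfairness by the number needed to remove all envy.

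Our construction has a similar feature. We build into certain items a cost that one type of agent does not incur and the other type perceives. This reserves many bundles for a single type, and we arrange that there are too few agents of that type to take them.

Their measure also has a version for shares. Call an allocation of chores *MMS up to $k$ dubious chores* if one can announce at most $k$ fictitious copies of chores so that each agent's real cost is at most her $n$-bundle maximin share of the enlarged set.

**Corollary 2.** *Let $k=\lfloor(\log^*n-1)/25000\rfloor$ and suppose $k\ge1$. Each of the following is impossible in some additive instance with $n$ agents:*

1. *a 1-out-of-$(n+k)$ MMS allocation of goods, or a 1-out-of-$(n-k)$ MMS allocation of chores;*
2. *an allocation of goods that gives all but $k$ agents their MMS;*
3. *giving every agent her original MMS after adding $k$ copies of goods, or after discarding $k$ chores;*
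4. *an allocation that is MMS up to $k$ dubious chores.*

*Proof.* Apply Theorem 1 with $c=k$. Item 1 is immediate. Item 2 and the chores part of item 3 follow from $\mu^n\ge\mu^{n+k}$ and $\bar\mu^n\le\bar\mu^{n-k}$. Deleting $k$ copies from an allocation affects at most $k$ agents, so item 2 gives the goods part of item 3. For item 4, put each fictitious copy in a bundle of its own. No single chore costs more than $\bar\mu^{n-k}$, so the $n$-bundle share of the enlarged set is at most the original $\bar\mu^{n-k}$. ∎

### Method and credits

There are two types of agents, $A$ and $B$. Each type can partition the items into $N$ triples that it finds acceptable. The triples encode intervals that must cover a red region and a blue region of the real line. A tree gadget forces nearly all of the longest intervals into one region. The other region then requires either about $N/2$ agents of type $A$ or about $3N/4$ agents of type $B$. A population that is 40% type $A$ and 60% type $B$ meets neither requirement.

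Several ingredients are borrowed:

- Perturbing a large common valuation follows [9, 15].
- The rapidly growing degrees in our tree follow Chalermsook and Chuzhoy's integrality gap for fire containment [6].
- The two-colour stopping rule follows a construction of Pálvölgyi [17].
- Encoding intervals by items, and letting two trees compete for one stock of lengths, are ideas we recall from the recent construction of unbounded configuration-LP gaps for bin packing [16]. An $\Omega(\log^*\mathrm{OPT})$ gap with three items per bin is proved in [19].

Such a gap does not by itself give an MMS counterexample. It separates fractional from integral partitions for one valuation, whereas maximin shares are defined by integral partitions and are always attainable when there is only one valuation. We need two integral solutions that cannot be mixed, even approximately, in the proportions of the population. The proof below is self-contained.

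## 2. Reduction to a statement about triples

A *triple system of order $N$* is a set $M$ of $3N$ items with two additive integer *score* functions $s_A,s_B$, which may be negative. For some $P\le N$, the items consist of
$$P\text{ starts},\qquad P\text{ ends},\qquad N-P\text{ anchors},\qquad 2N-P\text{ tokens}.$$
A *span* consists of a start, an end and a token. A *pack* consists of an anchor and two tokens. For $\tau\in\{A,B\}$, a *$\tau$-triple* is a span or pack $S$ with $s_\tau(S)\ge0$.

A *labelled family* is a family of pairwise disjoint triples, each labelled with a type $\tau$ for which it is a $\tau$-triple.

**Proposition 3.** *Let $K\ge1$ and $N\ge\operatorname{tow}(200K+2)$ be integers. There is a triple system of order $N$, with item scores of absolute value at most $N^2$, such that:*

*(i) for each $\tau\in\{A,B\}$, the items can be partitioned into $N$ $\tau$-triples;*

*(ii) every labelled family of at least $N-K$ triples has more than $0.45N$ labels $A$ or more than $0.65N$ labels $B$.*

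**Proof of Theorem 1 from Proposition 3.** Set $K=122c$. Set $N=n+c$ for goods and $N=n-c$ for chores. Since $n\ge21c$, in both cases $n\le1.05N$ and
$$N\ge n/2\ge\operatorname{tow}(25000c-1)\ge\operatorname{tow}(200K+2).$$
Take the triple system of Proposition 3. Let $\lfloor 2n/5\rfloor$ agents have type $A$ and the rest type $B$. There are at most $0.42N$ agents of type $A$ and at most $0.63N+1\le0.65N$ of type $B$. Hence (ii) gives:

> (∗) In any allocation, fewer than $N-K$ agents hold a bundle that is a $\tau$-triple for their own type $\tau$.

Give each item a *weight* $\beta$ as follows.

| start | end | anchor | token |
|---|---|---|---|
| 23 | 16 | 18 | 21 |

Then $\beta(M)=60N$. We claim that the sets of weight exactly 60 are precisely the spans and packs. Such a set has three items, since $2\cdot23<60<4\cdot16$. Subtracting 20 from the weights gives $3,-4,-2,1$. Three of these numbers, with repetition allowed, can sum to zero only if exactly two are odd. This leaves $(3,1,-4)$ and $(1,1,-2)$, proving the claim.

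Let $W=5N^2$.

*Goods.* Type $\tau$ has valuation $v_\tau=W\beta+s_\tau$. All item values are positive integers. By (i), $\mu^N(v_\tau)\ge60W$.

A set of weight at most 59 has at most three items, so its value is at most $59W+3N^2<60W$. Thus a bundle that meets the share of type $\tau$ is either a $\tau$-triple or has weight at least 61.

Suppose that some $n-c=N-2c$ agents all receive their shares. Their bundles each have weight at least 60 and together have weight at most $60N$. So at most $120c$ of them have weight at least 61. At least $N-122c=N-K$ of these agents therefore hold triples of their own type, contradicting (∗).

*Chores.* Type $\tau$ has cost function $v_\tau=W\beta-s_\tau$. All item costs are positive integers. By (i), $\bar\mu^N(v_\tau)\le60W$.

A set of weight at least 61 has a subset of at most four items with weight at least 61. Its cost is therefore at least $61W-4N^2>60W$. Thus a bundle that meets the share of type $\tau$ is either a $\tau$-triple or has weight at most 59.

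Suppose that all $n$ agents meet their shares and at most $c$ chores are unallocated. The $n$ bundles each have weight at most 60 and together have weight at least $60N-23c=60n-83c$. So at least $n-83c\ge N-K$ of them have weight exactly 60, again contradicting (∗). ∎

The rest of the paper proves Proposition 3.

## 3. A two-coloured tree

Put $D=100K$. We build a rooted tree $T$ one level at a time. The root is uncoloured, and every other node is red or blue.

A node is a *leaf* if the path from the root to it, including the node itself, contains $D$ red nodes or $D$ blue nodes. Otherwise it is *internal*. Number the internal nodes $1,2,\dots$ in order of depth, breaking ties arbitrarily. Internal node $i$ has $2^i$ red children and $2^i$ blue children.

Internal nodes have depth at most $2D-2$, so $T$ is finite. Let $h$ be the number of internal nodes, $g$ the number of non-root nodes, and $L$ the number of leaves. For a non-root node $u$, let $p(u)$ be the number of its parent. Then $p$ strictly increases down every path. Each node counts as its own ancestor and descendant.

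**Lemma 4.**

*(a) Every leaf has exactly $D$ ancestors of its own colour. Every non-root node has a descendant leaf of its own colour.*

*(b) Suppose there are $2^j$ markers of index $j$, for $j=1,\dots,h$. Each marker is placed on at most one non-root node, and a marker of index $j$ may be placed on $u$ only if $j\le p(u)$. Then some leaf has no marked ancestor.*

*(c) We have $D\le h$, $\ D\le g<2^{h+2}$, and $h+2\le\operatorname{tow}(2D)$.*

*Proof.* (a) A path stops when one colour first appears for the $D$-th time, and this is the colour of the leaf. For the second statement, repeatedly move to a child of the same colour.

(b) The $2^{i+1}$ children of internal node $i$ can receive only markers of index at most $i$. There are $2^{i+1}-2$ such markers. So every internal node has an unmarked child. Follow unmarked children from the root to a leaf.

(c) The all-red path shows that $h,g\ge D$. Also $g=\sum_{i=1}^h2^{i+1}=2^{h+2}-4$. Let $h_t$ be the number of internal nodes of depth at most $t$. Then $h_0+2=3\le\operatorname{tow}(2)$, and
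$$h_{t+1}+2\le 3+\sum_{i=1}^{h_t}2^{i+1}<2^{h_t+2}.$$
By induction, $h_t+2\le\operatorname{tow}(t+2)$. Take $t=2D-2$. ∎

## 4. The triple system

### 4.1 Parameters

Let $H=h+2\ge4$. By Lemma 4(c), $N\ge\operatorname{tow}(2D+2)\ge2^{2^H}$. Hence
$$50g^2\le2^{2H+6}\le N,\qquad (2g)^h\le2^{H^2}\le N. \tag{1}$$
Define integers $q,r,Q,\eta$ by
$$N=DL+4Dq+r,\quad 0\le r<4D,\qquad Q=Dq,\qquad \eta=Kq=Q/100.$$
Since $D,L\le g$, inequality (1) gives $q\ge12g$. Since also $g\ge100$, we obtain
$$K\le\eta,\qquad g/2+D\le\eta,\qquad 4Q\le N\le4Q+D(g+4)\le4.1Q. \tag{2}$$
Finally, define the lengths
$$\lambda_j=(2g)^{h+1-j}\quad(1\le j\le h),\qquad \Lambda=2(g+2q)\lambda_1.$$
Thus $\Lambda>\lambda_1>\dots>\lambda_h\ge200$.

### 4.2 Layout on the line

The red nodes form a forest in which the parent of a node is its nearest red proper ancestor in $T$, if it has one. Define the blue forest in the same way. We assign to each non-root node $u$ a closed interval $I_u$ of length $\lambda_{p(u)}$. We also create $q$ *red ports* and $2q$ *blue ports*, each with an interval of length 7. All endpoints are integers.

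First place the intervals of the roots of the red forest and of the red ports in $[0,\Lambda]$, from left to right, with gaps of length $\lambda_1$. Do the same for blue in $[2\Lambda,3\Lambda]$. They fit because each colour has at most $g+2q$ such intervals, each of length at most $\lambda_1$.

Then proceed down each forest. If $u$ has children in its forest, place their intervals inside $I_u$, from left to right, with gaps of length $\lambda_{p(u)+1}$. There are at most $g$ children, each with an interval of length at most $\lambda_{p(u)+1}$. They fit because $\lambda_{p(u)}=2g\lambda_{p(u)+1}$.

A *site* is a leaf of $T$ or a port. The intervals of the sites are pairwise disjoint, and we order all sites from left to right. Every port is at distance at least $\lambda_1$ from every other site. Sites of different colours are at distance at least $\Lambda$.

**Lemma 5.** *Let $J$ be an interval of length at most $\lambda_j$ that contains the interval of some leaf. There is a non-root node $u$ with $p(u)\ge j$ that is an ancestor of every leaf whose interval lies in $J$.*

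*Proof.* Choose a leaf $x$ with $I_x\subseteq J$. Comparing lengths gives $p(x)\ge j$. Let $u$ be the highest ancestor of $x$ in its forest with $p(u)\ge j$.

Let $y$ be a leaf that does not descend from $u$. If $x$ and $y$ do not lie in the same tree of the same forest, their intervals are at distance at least $\lambda_1\ge\lambda_j$. Otherwise, their lowest common ancestor $w$ in the forest is a proper ancestor of $u$. Then $p(w)+1\le j$, and the two intervals are at distance at least $\lambda_{p(w)+1}\ge\lambda_j$. In both cases $I_y\not\subseteq J$, because $I_x$ has positive length. ∎

### 4.3 Items and scores

Let $a_x$ be the left endpoint of the interval of site $x$. Each site has a *width* $w_\tau(x)$ for each type $\tau$. For a leaf, both widths equal the length of its interval.

A red port has real width 3 and is intended for type $A$. A blue port has real width 1 and is intended for type $B$. Each port also carries an extra cost of 4, which the intended type does not incur and the other type perceives. So the widths are:

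| | $w_A$ | $w_B$ |
|---|---|---|
| red port | 3 | 7 |
| blue port | 5 | 1 |

Put $b^\tau_x=a_x+w_\tau(x)$. Then $[a_x,b_x^\tau]$ has positive length and lies in the interval of $x$.

**Starts and ends.** Each site $x$ has $D$ starts, with $s_\tau=a_x$, and $D$ ends, with $s_\tau=-b_x^\tau$. So $P=DL+3Q$.

**Anchors.** There are $N-P=Q+r$ anchors. Of these, $Q$ are *main* anchors, with score $-4$ for both types. The other $r$ have score 0 for both types.

**Tokens.** There are $2N-P$ tokens.

| Token | Number | $s_A$ | $s_B$ |
|---|---|---|---|
| long | $D$ | $\Lambda$ | $\Lambda$ |
| tree token of index $j$, for $1\le j\le h$ | $2^j$ | $\lambda_j$ | $\lambda_j$ |
| high | $Q$ | 3 | 4 |
| low | $2Q$ | 2 | 1 |
| blank | all the rest | 0 | 0 |

Call the long and tree tokens *large*, and the high and low tokens *small*. By (2), there are $D+g/2\le\eta$ large tokens. The number of blanks is nonnegative, since $3Q+\eta\le N\le2N-P$.

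By (1), every score has absolute value at most $3\Lambda\le18q\lambda_1\le N^2$.

A span with a start at site $y$, an end at site $z$ and token $t$ is a $\tau$-triple exactly when
$$b_z^\tau-a_y\le s_\tau(t). \tag{3}$$

## 5. Each type can partition the items

We prove Proposition 3(i). Fix a type $\tau$. A *block* is a nonempty set of sites $x_1<\dots<x_k$ together with a token $t$ such that $b^\tau_{x_k}-a_{x_1}\le s_\tau(t)$. A block yields $k$ spans:

- a start of $x_1$, an end of $x_k$, and the token $t$;
- for each $i<k$, a start of $x_{i+1}$, an end of $x_i$, and a blank.

By (3), all of these are $\tau$-triples. They use one start and one end of each site of the block.

**Type $A$.** Form the following blocks.

1. For each long token, take all blue sites.
2. For each red node $u$, take the red leaves descending from $u$, with a tree token of index $p(u)$. These leaves lie in $I_u$, and there is at least one by Lemma 4(a). Exactly $2^j$ red nodes have $p(u)=j$, so each tree token is used once.
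3. For each red port, form $D$ blocks consisting of that port alone, each with a high token. This uses all $Q$ high tokens.

Pack each main anchor with two low tokens. Such a pack has $A$-score $-4+2+2=0$.

**Type $B$.** Form the following blocks.

1. For each long token, take all red sites.
2. For each blue node $u$, take the blue leaves descending from $u$, with a tree token of index $p(u)$.
3. For each blue port, form $D$ blocks consisting of that port alone, each with a low token. This uses all $2Q$ low tokens.

Pack each main anchor with a high token and a blank. Such a pack has $B$-score $-4+4+0=0$.

For both types, pack each remaining anchor with two blanks. Every site lies in exactly $D$ blocks; for the leaves in step 2 this is Lemma 4(a). So every start, end, anchor and non-blank token is used exactly once. The $P$ spans and $N-P$ packs need $2N-P$ tokens in total, so the blanks are also used exactly. This proves (i). ∎

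## 6. The two partitions cannot be mixed

We prove Proposition 3(ii). Fix a labelled family of at least $N-K$ triples. In this section, "span" and "pack" refer to members of this family.

Each triple contains exactly one item that is a start or an anchor, and there are $N$ such items. Hence at most $K$ starts and anchors are unused.

A span with its start at $y$ and its end at $z$ *crosses* a site $x$ if $y\le x\le z$. If the span has label $\tau$, its interval $[a_y,b_z^\tau]$ then contains $[a_x,b_x^\tau]$. By (3), the length of that interval is at most the $\tau$-score of its token. Together with the distances in Section 4.2, this gives three facts.

- **(F1)** If a span labelled $\tau$ crosses $x$, its token has $\tau$-score at least $w_\tau(x)$. In particular, a span with a blank crosses no site, and only spans with large tokens cross leaves.
- **(F2)** No span crosses sites of both colours.
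- **(F3)** A span that crosses a port and does not have a long token crosses no other site.

**Step 1: every site is crossed by at least $D-K$ spans.**

Let $x$ be the $k$-th site from the left. At least $kD-K$ spans have their start at one of the first $k$ sites. At most $(k-1)D$ of these have their end at one of the first $k-1$ sites. All the others cross $x$.

**Step 2: for some colour, at most $K$ spans with long tokens cross sites of that colour.**

Consider each span that has a tree token and crosses a leaf. Let $j$ be the index of its token. Apply Lemma 5 to the interval of the span, and place a marker of index $j$ on the resulting node. That node is an ancestor of every leaf crossed by the span.

These markers satisfy the hypothesis of Lemma 4(b). So some leaf $x$ has no marked ancestor, and no span with a tree token crosses $x$. By Step 1 and (F1), at least $D-K$ spans with long tokens cross $x$. There are only $D$ long tokens. By (F2), at most $K$ spans with long tokens cross sites of the colour opposite to that of $x$. Call that opposite colour *exposed*.

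**Step 3: two counts.**

Call a span *forced* if it has a small token and crosses a port of the exposed colour. By Steps 1 and 2, each such port is crossed by at least $D-2K$ spans without long tokens. By (F3), different ports give different spans. None of these spans has a blank, and at most $\eta$ of them in total have tree tokens. Hence the number of forced spans is at least
$$
\begin{cases}
q(D-2K)-\eta=Q-3\eta & \text{if red is exposed},\\
2q(D-2K)-\eta=2Q-5\eta & \text{if blue is exposed}.
\end{cases} \tag{4}
$$

Call a pack *plain* if it has a main anchor and no large token. At most $K\le\eta$ main anchors are unused, and there are at most $\eta$ large tokens. So the number $Y$ of plain packs satisfies
$$Y\ge Q-2\eta. \tag{5}$$

**Step 4: if red is exposed, more than $0.45N$ triples have label $A$.**

A red port has $B$-width 7, while small tokens have $B$-score at most 4. Its $A$-width is 3, while low tokens have $A$-score 2. By (F1), every forced span therefore has label $A$ and a high token.

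By (4), at most $3\eta$ high tokens lie outside forced spans. By (5), at least $Q-5\eta$ plain packs contain no high token. Each of these has $B$-score at most $-4+1+1<0$, so it has label $A$. The number of labels $A$ is thus at least
$$(Q-3\eta)+(Q-5\eta)=1.92Q>0.45N,$$
using $N\le4.1Q$.

**Step 5: if blue is exposed, more than $0.65N$ triples have label $B$.**

A blue port has $A$-width 5, while small tokens have $A$-score at most 3. By (F1), every forced span has label $B$. By (4), at most $Q+5\eta$ of the $3Q$ small tokens lie outside forced spans.

Every plain pack contains at least one small token. A plain pack labelled $A$ contains two, because $-4+3<0$. If $Y_B$ plain packs have label $B$, it follows that
$$2(Y-Y_B)+Y_B\le Q+5\eta.$$
By (5), $Y_B\ge2Y-Q-5\eta\ge Q-9\eta$. The number of labels $B$ is thus at least
$$(2Q-5\eta)+(Q-9\eta)=2.86Q>0.65N.$$

This proves (ii), and completes the proofs of Proposition 3 and Theorem 1. ∎

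## 7. What remains open

Let $d(n)$ be the least $d$ such that every additive goods instance with $n$ agents has a 1-out-of-$d$ MMS allocation. Theorem 1 and the upper bound of Feige and Grinberg [8] give
$$\Omega(\log^*n)\le d(n)-n\le O(\log^2n).$$
So $d(n)-n$ tends to infinity, but its rate of growth remains open. Our counterexamples are extremely large, and we have not optimised the constants. The smallest $n$ with $d(n)>n+1$ is also unknown.

## References

1. E. Aigner-Horev and E. Segal-Halevi. Envy-free matchings in bipartite graphs and their applications to fair division. *Information Sciences* 587, 2022.
2. H. Akrami, J. Garg, E. Sharma and S. Taki. Improving approximation guarantees for maximin share. *EC*, 2024.
3. H. Akrami et al. Fair division via resource augmentation. arXiv:2502.09377.
4. S. Barman, S. Rammohan and A. Sethia. Exact maximin share fairness via adjusted supply. arXiv:2502.03789.
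5. E. Budish. The combinatorial assignment problem: approximate competitive equilibrium from equal incomes. *Journal of Political Economy* 119(6), 2011.
6. P. Chalermsook and J. Chuzhoy. Resource minimization for fire containment. *SODA*, 2010.
7. T. Ezra and T. Garbuz. Fair share allocations for almost all agents. arXiv:2609.33234.
8. U. Feige and V. Grinberg. Almost-MMS allocations with small agent redundancy. arXiv:2611.05360.
9. U. Feige, A. Sapir and L. Tauber. A tight negative example for MMS fair allocations. *WINE*, 2021.
10. J. Garg, X. Huang and E. Segal-Halevi. Improved maximin share approximations for chores by bin packing. *AAAI*, 2025.
11. H. Hosseini, J. Kavner, T. Wąs and L. Xia. Distribution of chores with information asymmetry. arXiv:2305.02986.
12. H. Hosseini and A. Searns. Guaranteeing maximin shares: some agents left behind. *IJCAI*, 2021.
13. H. Hosseini, A. Searns and E. Segal-Halevi. Ordinal maximin share approximation for goods. *JAIR* 74, 2022.
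14. H. Hosseini, A. Searns and E. Segal-Halevi. Ordinal maximin share approximation for chores. *AAMAS*, 2022.
15. D. Kurokawa, A. D. Procaccia and J. Wang. Fair enough: guaranteeing approximate maximin shares. *Journal of the ACM* 65(2), 2018.
16. OpenAI. Additive hardness and unbounded configuration gaps in bin packing. Manuscript, 2026. Cited from memory, for attribution only.
17. D. Pálvölgyi. Indecomposable coverings with concave polygons. *Discrete & Computational Geometry* 44, 2010.
18. Schwerdtfeger. 1-out-of-5 maximin-share allocations always exist for four agents. arXiv:2607.18139.
19. *Additive $\Omega(\log^*\mathrm{OPT})$ gap for bin packing with three items per bin.* arXiv:2611.09447.
20. *Improved impossibility bounds for maximin share allocations.* arXiv:2609.15085.
21. *Asymptotic inapproximability bounds for MMS allocations.* arXiv:2612.06238.
22. *MMS allocation for chores with item disposals.* arXiv:2610.25320.
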